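\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\GLF}{\ensuremath{\mathrm{GLF}}}
\newcommand{\EX}{\mathbb{E}}

\title{Weighted Flow Time with No Clairvoyance and No Extra Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online preemptive scheduling on a single machine to minimize total \emph{weighted flow time}, when the size of a job stays hidden until it completes. For unit weights, the best randomized competitive ratio on $n$ jobs is $\Theta(\log n)$ [Becchetti and Leonardi, 2004]. For arbitrary weights, the known polylogarithmic guarantees need either a faster machine or information about job sizes.

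\medskip We show that neither is needed. We give a randomized non-clairvoyant algorithm that is $O(\log n\,(\log\log n)^2)$-competitive at unit speed, regardless of the range of weights and sizes. This is optimal up to the factor $(\log\log n)^2$. The algorithm is told an upper bound $n$ on the number of jobs and a lower bound on their sizes.

\medskip The algorithm ranks jobs by optimistic estimates of their remaining time, as is also done in $\eps$-clairvoyant scheduling. A heavy job may run ahead of its rank until enough light jobs have gathered in front of it. The main step of the proof shows that the harm done by these exceptions decays geometrically.
\end{abstract}

\section{Introduction}

Jobs arrive over time at a single machine that allows preemption. Job $j$ has a release time $q_j$, a size $p_j$, and a weight $w_j$. If it completes at time $C_j$, it costs $w_j(C_j-q_j)$, and the sum of these costs is the \emph{weighted flow time}. An operating system typically knows the priority of a job but not its length. This is the \emph{non-clairvoyant} setting: the scheduler sees $w_j$ on release and learns $p_j$ only on completion.

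For unit weights, Motwani, Phillips, and Torng~\cite{MPT94} proved lower bounds of $\Omega(n^{1/3})$ for deterministic algorithms and $\Omega(\log n)$ for randomized ones. Kalyanasundaram and Pruhs~\cite{KP03} introduced the Randomized Multilevel Feedback algorithm (RMLF) and showed that it is $O(\log n\log\log n)$-competitive. Becchetti and Leonardi~\cite{BL04} then obtained the tight bound $O(\log n)$.

Much less is known with weights. Ignoring them gives a ratio of $O(W\log n)$, where $W$ is the ratio of the largest to the smallest weight. Good guarantees have so far required either a machine faster than that of the optimum~\cite{KC03,BD07} or predictions of the sizes~\cite{ALT21}. Azar, Leonardi, and Touitou~\cite{ALT21} point out the lack of a non-clairvoyant counterpart to their results. This leaves a basic question:
\begin{quote}
\emph{Is there a non-clairvoyant algorithm for weighted flow time that is $\mathrm{polylog}(n)$-competitive without speed augmentation?}
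\end{quote}

\subsection{Our Results}

There is such an algorithm, and weights turn out to cost almost nothing.

\begin{theorem}[Main Theorem]\label{thm:main}
For every $n$ there is a randomized non-clairvoyant algorithm for weighted flow time on a single machine that is $O(\log n\,(\log\log n)^2)$-competitive against an oblivious adversary, on all instances with at most $n$ jobs, each of size at least $1$.
\end{theorem}

The lower bound on the sizes only fixes the first time quantum, as in RMLF. Any positive lower bound can be scaled to $1$, and it does not enter the ratio.

\paragraph{Tightness.} The $\Omega(\log n)$ lower bound of~\cite{MPT94} holds for unit weights, even when $n$ and the minimum size are known. So Theorem~\ref{thm:main} determines the randomized competitive ratio up to a factor of $O((\log\log n)^2)$. We do not close this last gap.

\paragraph{Scheduling with Predictions.} Most of our argument is deterministic, and it also applies when each job arrives with a prediction $\hat p_j$ such that $\hat p_j/\mu_1\le p_j\le\mu_2\hat p_j$. Let $\mu=\mu_1\mu_2$ be the \emph{distortion}.

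\begin{theorem}[Predictions]\label{thm:pred}
Given a bound $\hat P\ge4$ on the ratio of any two predictions, there is a deterministic $O(\mu\log\log\hat P+\log\hat P)$-competitive algorithm for weighted flow time. It does not need to know $\mu$.
\end{theorem}

The previous bounds are $O(\mu^3\log(\mu P))$, $O(\mu^3\log(\mu D))$, and $O(\mu^2\log W)$, where $P$ and $D$ are the size and density ratios~\cite{ALT21}. Those algorithms need $\mu$ but not $\hat P$. Note that any two predictions differ by a factor of at most $\mu P$.

\subsection{Our Proof Technique}

\paragraph{Optimism without a Signal.} Our ranking of jobs resembles the Shortest Lower-bound First algorithm of Gupta, Kaplan, Lindermayr, Schl\"oter, and Yingchareonthawornchai~\cite{GKLSY25}. In the $\eps$-clairvoyant model, a job reveals its size when an $\eps$ fraction of it remains. A job that is still silent after $e$ units of work therefore needs at least $\eps e$ more. They run the job with the smallest such lower bound and prove a ratio of $\lceil1/\eps\rceil$ for unit weights.

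We receive no signal, but the random thresholds of RMLF imitate one. A job that is stopped at a threshold after $e$ units is likely to need $\Omega(e/\log n)$ more. We sort the jobs by this optimistic estimate divided by weight, rounded to a \emph{level}.

\paragraph{Heavy Jobs.} This order cannot be followed strictly. A job of huge weight $w$ may be almost finished when a long stream of short unit-weight jobs begins. Serving the stream first costs $w$ per time unit, while the optimum pays almost nothing. So we let a job of weight $w$ hold back the lighter jobs ahead of it until they weigh about $aw$ in total, where $a=\Theta((\log\log n)^2)$.

\paragraph{The Volume Lemma.} As in~\cite{GKLSY25}, we fix a target time $t$, look for earlier times after which part of the queue is frozen, and compare remaining volumes with the optimum. We need one such time per level, and each leaves a set of held-back jobs unaccounted for. Paying for these sets separately would lose the number of levels. We show that each new set is caused either by a job that the optimum has not finished, or by a job of the previous set. In the second case the weight scale halves. Hence all the sets together weigh only $O(a)$ times the active weight of the optimum.

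\paragraph{Partial Jobs.} The estimate says nothing about a job that was interrupted between two thresholds. To keep such jobs rare, a job sometimes yields the machine to a nearby interrupted job of the same weight. This could disturb the frozen part of the queue. We prevent that by making the two jobs hold back exactly the same lighter jobs, through a system of \emph{credits}.

\paragraph{Scanning Backwards.} The set of active jobs depends on the thresholds, so it could be biased towards jobs whose estimates are wrong. We observe that the active jobs of one weight can be recovered from the list of their levels, by reading the input backwards. This allows a union bound over lists of levels. Specifying a level takes $O(\log\log n)$ bits, and only $O(\log\log n)$ weights are critical at any time. These are the two extra factors in Theorem~\ref{thm:main}.

\subsection{Related Work}

\paragraph{Known Sizes.} With known sizes, weighted flow time admits the ratios $O(\log^2P)$~\cite{CKZ01}, $O(\log W)$~\cite{BD07}, and $O(\log\min\{P,D,W\})$~\cite{AT18}. No constant ratio is possible, either deterministically~\cite{BC09} or with randomization~\cite{Lin26}. The idea of serving dense light jobs only after they outweigh a heavy job appears in~\cite{CKZ01,ALT21}. Our covering rule is a local form of it.

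\paragraph{Resource Augmentation.} Kim and Chwa~\cite{KC03} and Bansal and Dhamdhere~\cite{BD07} gave constant-competitive non-clairvoyant algorithms for weighted flow time with extra speed. Speed $1+\eps$ suffices, even on unrelated machines~\cite{IKMP14}.

\paragraph{Partial Information.} For unit weights, the ratio with predictions was improved from $O(\mu^2)$~\cite{ALT21} to $O(\mu\log\mu)$~\cite{ALT22} and then to $O(\mu)$~\cite{GKPW26}. Predictions that arrive during processing are treated in~\cite{GKLSY26}. Following~\cite{BLMP04}, all these algorithms limit the number of interrupted jobs, and we borrow this principle.

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} gives the algorithm and states three lemmas, from which Section~\ref{sec:main} derives Theorem~\ref{thm:main}. The lemmas are proved in Sections~\ref{sec:det} and~\ref{sec:scan}. Section~\ref{sec:pred} proves Theorem~\ref{thm:pred}.

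\section{Preliminaries}\label{sec:prelim}

Jobs are numbered in order of release, and a job with a larger number is \emph{newer}. We round all weights up to powers of two, losing a factor of $2$. A job is \emph{active} if it is released and unfinished, and \emph{waiting} if it is active and not running. We write $r_j$ for the remaining time of $j$ in the algorithm's schedule and $w(S)$ for the total weight of a set $S$.

Let $A(t)$ be the algorithm's active weight at time $t$, so that its cost is $\int A(t)\,dt$. Fix an optimal schedule, of cost $\mathrm{OPT}$, and let $O(t)$ be its set of active jobs. Our algorithms never idle while a job is active, so $O(t)\neq\emptyset$ whenever $A(t)>0$. Let $B(t)$ be the smallest power of two that is at least $w(O(t))$, with $B(t)=0$ if $O(t)=\emptyset$. Then $\int B(t)\,dt\le2\,\mathrm{OPT}$.

A \emph{level rule} gives each active job an integer level $\ell_j$. A job is released at some level and is \emph{promoted} to the next level at finitely many values of its elapsed time. We require that
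\begin{equation}\label{eq:level}
\text{a job $j$ at level $y$ has elapsed time at most } w_j2^{y+1}.
\end{equation}
An active job is \emph{partial} if it has been run at its current level, and \emph{fresh} otherwise.

An \emph{event} is a release, a promotion, or a completion. The algorithm makes decisions only at events. The state \emph{at} time $\tau$ is the state after all events and decisions at $\tau$.

\section{The Algorithm and Analysis}\label{sec:alg}

\subsection{Guarded Lower-bound First}

The scheduler \GLF{} works with any level rule. It has parameters $a\ge8$ and $M\ge8a$.

A \emph{cell} holds the active jobs of one weight and one level, in the order in which they entered it. We sort the cells by increasing level, breaking ties by weight. Their concatenation is the \emph{queue}, and earlier jobs in it are \emph{ahead} of later ones. For $i$ ahead of $j$, let $w(i,j)$ be the total weight of the jobs strictly between them. For cells $X$ ahead of $Y$ of the same weight $w$, let $\lambda(X,Y)$ be the total weight of the jobs between them that are \emph{lighter than $w$}. This quantity is additive along cells of weight $w$.

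Each nonempty cell $X$ has a \emph{credit} $\kappa(X)\ge0$. As an argument of $\kappa$ or $\lambda$, a job stands for its cell. Suppose a job enters an empty cell $Y$. Let $X$ be the nearest cell of the same weight ahead of $Y$ that was nonempty just before this move. We set
\begin{equation}\label{eq:newcell}
\kappa(Y)=\max\{0,\ \kappa(X)-\lambda(X,Y)\},
\end{equation}
or $\kappa(Y)=0$ if there is no such $X$.

\begin{defn}[Claims and Covering]
The \emph{claim} of job $j$ is $b_j=aw_j-\kappa(j)$. Job $j$ \emph{covers} job $i$ if $i$ is ahead of $j$ and $w(i,j)<b_j-b_i$. The \emph{favorite} is the first job in the queue that no job covers.
\end{defn}

The last job is never covered, so a nonempty queue has a favorite. At an event time, \GLF{} first removes or promotes the running job if necessary. It then inserts the released jobs, oldest first. If the queue is nonempty, it proceeds as follows.
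\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item Let $x$ be the favorite and $w=w_x$. Let $z$ be the first partial job of weight $w$, if there is one.
\item Run $x$, unless all of the following hold: $x$ is fresh, the active weight is less than $Mw$, the job $z$ exists, $\kappa(z)\le aw/8$, and $w(x,z)\le aw/8$.
\item If they all hold, set $\kappa(X)=\kappa(z)+\lambda(X,z)$ for every nonempty cell $X$ of weight $w$ ahead of the cell of $z$. If this changes a credit, return to Step 1. Otherwise run $z$; we say that $x$ \emph{defers} to $z$.
\end{enumerate}
Lemma~\ref{lem:basic} shows that $x$ is the first job of its weight, so $z$ is behind $x$ when $x$ is fresh. At one event time, Step 3 changes credits at most once per weight. Hence the loop ends.

\subsection{Random Levels}\label{sec:random}

For Theorem~\ref{thm:main} we use a variant of the exponential thresholds of~\cite{KP03,BL04}. Assume $n\ge4$ and set
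\[
K=2\ln n,\quad L=10+5\lceil\log_2n\rceil,\quad h=\lceil\log_2(4L)\rceil,\quad a=2^{13}h^2,\quad M=2^{16}Lh.
\]
Then $M\ge8a$ and $\log_2M\le5h$. Each job $j$ independently draws $\xi_j\in(0,\ln n)$ with density proportional to $e^{-\xi}$. For each integer $y$, let
\[
\theta_{j,y}=w_j2^y\Big(1-\frac{\xi_j}{K}\Big)\in\big(w_j2^{y-1},\,w_j2^y\big).
\]
Job $j$ is released at level $-\log_2w_j$. It is promoted from $y$ to $y+1$ if it is unfinished when its elapsed time reaches $\theta_{j,y+1}$. This rule is non-clairvoyant and satisfies~\eqref{eq:level}.

Define the \emph{slack} $\rho_{j,y}=K(p_j-\theta_{j,y})/(w_j2^y)$, and say that $j$ \emph{survives} $y$ if $\rho_{j,y}>0$. An active job survives its current level; for the initial level this uses $p_j\ge1$. A fresh job at level $y$ has elapsed time at most $\theta_{j,y}$, so
\begin{equation}\label{eq:slack}
r_j\ge w_j2^y\rho_{j,y}/K.
\end{equation}

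\subsection{The Main Technical Statements}

Fix a target time $t$ that is not an event time and has $A(t)>0$. Write $A$, $B$, and $O$ for $A(t)$, $B(t)$, and $O(t)$. The first two lemmas are deterministic and hold for every level rule. Their statements refer to the state at time $t$.

\begin{defn}[Admissible Level]
An integer $y$ is \emph{admissible} for an active job $j$ in either of two cases:
\begin{itemize}[nosep]
\item $y=\ell_j$; or
\item $y<\ell_j$, $w_j\ge4B$, and the active jobs with levels in $(y,\ell_j]$ weigh at most $aw_j/4$ in total.
\end{itemize}
\end{defn}

\begin{lemma}[Volume Lemma]\label{lem:volume}\leavevmode
\begin{enumerate}[(i),nosep]
\item Choose an admissible level $\hat y_j$ for each active job $j$. There is a set $E$ with $w(E)\le3MB$ that contains every active job of weight greater than $4\max\{A/a,B\}$ and satisfies
\[
\sum_{j\text{ active},\ j\notin E}r_j\,2^{-\hat y_j}\le52aB.
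\]
\item Suppose the active jobs of level at most $y$ weigh more than $2aB$, and the running job $z$ has level greater than $y$. Then $r_z\le3aB\cdot2^{y+1}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Spacing Lemma]\label{lem:spacing}
If $w>2A/M$, then at most $2+16A/(aw)$ jobs of weight $w$ are partial.
\end{lemma}

The third lemma concerns the random levels. Fix a weight $w$ and a set $\mathcal Y$ of $L$ consecutive integers, and consider only the jobs of weight $w$ released by time $t$.

\begin{defn}[Patterns]
A \emph{pattern} consists of an integer $m\ge1$, a nonempty list $y_1\le\dots\le y_N$ of levels in $\mathcal Y$, and a set $F\subseteq\{1,\dots,N\}$ containing $1$. It \emph{selects} jobs as follows: $j_1$ is the $m$-th newest job that survives $y_1$, and $j_k$ is the newest job older than $j_{k-1}$ that survives $y_k$. The pattern is \emph{feasible} if all these jobs exist. Its \emph{value} is then
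\[
R=\sum_{k\notin F}2^{y_k-y_{k-1}}\rho_{j_k,y_k}.
\]
\end{defn}

\begin{lemma}[Scan Lemma]\label{lem:scan}\leavevmode
\begin{enumerate}[(i),nosep]
\item Let $j_1,\dots,j_N$, with $N\ge1$, be the active jobs of weight $w$ with levels in $\mathcal Y$, listed newest first. Their levels are non-decreasing. The patterns with this list of levels select exactly these jobs, for some $m\le A/w$.
\item Fix $\Lambda,Q>0$. With probability at least $1-2/Q$, every feasible pattern satisfies
\[
(N-|F|)\ln(\Lambda/24)\le\Lambda R+h|F|+2\ln m+\ln Q.
\]
\end{enumerate}
\end{lemma}

\section{Proof of the Main Theorem}\label{sec:main}

In this section we assume the three lemmas. Event times have measure zero, so we ignore them. Let $C=\sum_jw_jp_j\le\mathrm{OPT}$.

The \emph{scale} of time $t$ is the power of two $\alpha$ with $\alpha/2<A\le\alpha$. Define
\[
\Lambda=\frac{\alpha}{KaB},\qquad y_0=\Big\lfloor\log_2\frac{C}{\alpha^2n^3}\Big\rfloor .
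\]
Both are deterministic once $t$ and $\alpha$ are fixed. Call $t$ \emph{overloaded} if $\Lambda\ge\Lambda_0$, where $\Lambda_0$ is a large absolute constant. Since $hM=8La$ and $L=O(K)$, we can choose $\Lambda_0$ so that every overloaded time satisfies
\begin{equation}\label{eq:over}
3MB\le\frac{\alpha}{100h}.
\end{equation}
In particular, $3aB\le\alpha/8$ and $4B\le2A/M\le4A/a$. An overloaded time is \emph{negligible} if the active jobs of level at most $y_0$ weigh more than $\alpha/8$.

\begin{lemma}\label{lem:negl}
In every execution, negligible times contribute at most $4C$ to the cost.
\end{lemma}
\begin{proof}
Let $z$ run at a negligible time of scale $\alpha$. If $\ell_z\le y_0$, its elapsed time is at most $2\alpha2^{y_0}$ by~\eqref{eq:level}. Otherwise its remaining time is at most $2\alpha2^{y_0}$ by Lemma~\ref{lem:volume}(ii). For fixed $z$ and $\alpha$, these times therefore have measure at most $4\alpha2^{y_0}$ and cost at most $4\alpha^22^{y_0}\le4C/n^3$. Every scale lies in $[w_j,2nw_j)$ for some job $j$, so there are at most $n^2$ scales. Sum over $z$ and $\alpha$.
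\end{proof}

\begin{lemma}\label{lem:tail}
Fix $t$ and $\alpha$ with $\Lambda\ge\Lambda_0$. The probability that $t$ has scale $\alpha$ and is not negligible is at most $4/\Lambda^2$.
\end{lemma}
\begin{proof}
Let $\mathcal Y=\{y_0+1,\dots,y_0+L\}$. Apply Lemma~\ref{lem:scan}(ii) to each weight $w\le\alpha$ with $Q=\Lambda^2\alpha/w$. The failure probabilities sum to at most $4/\Lambda^2$. Suppose that no application fails, and that $t$ has scale $\alpha$ and is not negligible. We derive a contradiction.

\medskip\noindent\emph{Counted jobs.} Call an active job \emph{counted} if its weight is at least $\alpha/(16n)$ and its level exceeds $y_0$. The counted jobs weigh at least $\alpha/2-\alpha/16-\alpha/8=5\alpha/16$. A counted job $j$ at level $y$ has $C\ge w_jp_j>w_j^22^{y-1}$. Thus $2^y<512n^2C/\alpha^2<2^{10}n^52^{y_0}$, and so $y\in\mathcal Y$.

For each weight, list the counted jobs newest first as $j_1,\dots,j_N$, with levels $y_1\le\dots\le y_N$. Call $j_k$ \emph{close} if $k\ge2$ and $y_{k-1}$ is admissible for $j_k$. In that case put $\hat y_{j_k}=y_{k-1}$. For all other active jobs put $\hat y_j=\ell_j$. Let $E$ be the set given by Lemma~\ref{lem:volume}(i). A counted job is \emph{tied} if it is close, fresh, and outside $E$. Otherwise it is \emph{loose}.

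\medskip\noindent\emph{Loose jobs have small total weight.} We bound the loose jobs outside $E$ according to their weight $w$.
\begin{itemize}
\item Let $w\le2A/M$. A cell has at most one partial job, and all its jobs except the newest are close. So at most $2L$ such jobs have weight $w$. Summed over $w$, they weigh at most $8LA/M=A/(2^{13}h)$.
\item Let $2A/M<w\le4A/a$, so that $w\ge4B$. The intervals $(y_{k-1},y_k]$ are disjoint, so at most $1+4A/(aw)$ counted jobs are not close. Adding the partial jobs from Lemma~\ref{lem:spacing} gives weight at most $3w+20A/a\le32A/a$. There are at most $\log_2M\le5h$ such weights, which contribute at most $160hA/a\le A/(50h)$.
\item All active jobs with $w>4A/a$ lie in $E$.
\end{itemize}
By~\eqref{eq:over}, $w(E)\le\alpha/(100h)$. Hence the loose jobs weigh at most $\alpha/(16h)$, and the tied jobs weigh at least $\alpha/4$. Also, every active job has weight at most $\max\{4A/a,w(E)\}\le\alpha/100$.

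\medskip\noindent\emph{Tied jobs have too much volume.} For each weight $w$ with a counted job, take the pattern from Lemma~\ref{lem:scan}(i) in which $F$ indexes the loose jobs. Let $R_w$ be its value. By~\eqref{eq:slack} and the Volume Lemma,
\[
\sum_wwR_w\le K\sum_{j\text{ tied}}r_j2^{-\hat y_j}\le52KaB=\frac{52\alpha}{\Lambda}.
\]
Multiply the inequality of Lemma~\ref{lem:scan}(ii) by $w$, use $m\le\alpha/w$, and sum over these weights:
\[
\frac\alpha4\ln\frac{\Lambda}{24}\le52\alpha+\frac{\alpha}{16}+3\sum_ww\ln\frac\alpha w+2\ln\Lambda\sum_ww.
\]
The weights are distinct powers of two that are at most $\alpha/100$. So $\sum_ww\le\alpha/50$ and $\sum_ww\ln(\alpha/w)\le\alpha\ln2\sum_{k\ge1}k2^{-k}=2\alpha\ln2$. We obtain $\frac14\ln(\Lambda/24)\le57+\frac1{25}\ln\Lambda$, which is false if $\Lambda_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t$. If $t$ is not overloaded, then $A\le\Lambda_0KaB$. By Lemma~\ref{lem:tail}, each scale with $\Lambda\ge\Lambda_0$ adds at most $4\alpha/\Lambda^2=4KaB/\Lambda$ to $\EX[A\cdot\mathbf 1(t\text{ is not negligible})]$. These terms form a geometric series, so this expectation is $O(Ka)\cdot B(t)$. We integrate over $t$ and add Lemma~\ref{lem:negl}. The expected cost is $O(Ka)\cdot\mathrm{OPT}$, and $Ka=O(\log n\,(\log\log n)^2)$.
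\end{proof}

\section{The Volume and Spacing Lemmas}\label{sec:det}

This section applies to any level rule and any parameters $a\ge8$ and $M\ge8a$.

\subsection{Properties of the Queue}

\begin{lemma}\label{lem:basic}
The following hold throughout the execution.
\begin{enumerate}[(a),nosep]
\item A nonempty cell $X$ of weight $w$ has $0\le\kappa(X)\le aw/4$. Moreover, $\kappa(X)\le\kappa(Y)+\lambda(X,Y)$ for every nonempty cell $Y$ of weight $w$ behind $X$.
\item Every job $i$ ahead of the favorite $x$ has a \emph{chain} $i=i_0,i_1,\dots,i_k=x$ of jobs with strictly increasing weights, each covered by the next. For $u\ge1$, the jobs between $i$ and $i_u$ that are not on the chain weigh less than $b_{i_u}-b_i$.
\item No job ahead of the running job $z$ is heavier than $z$. Together these jobs weigh at most $2aw_z$.
\item A job's claim does not increase while it stays in its cell. On promotion, the claim increases by at most the weight of the jobs it moves past. The value $\lambda(X,Y)$ does not decrease while $X$ and $Y$ are nonempty.
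\end{enumerate}
\end{lemma}
\begin{proof}
We show that (a) implies (b) and (c), and then that each change of state obeys (d) and preserves (a).

By (a), $\frac34aw_j\le b_j\le aw_j$. Also $b_j-b_i\le w(i,j)$ whenever $i$ is ahead of $j$ and $w_i=w_j$. So a job can only be covered by a strictly heavier job. Let $i$ be ahead of $x$, and let $j$ cover $i$. If $j$ is behind $x$, then $j$ does not cover $x$, and so
\[
w(i,x)\le w(i,j)-w(x,j)<(b_j-b_i)-(b_j-b_x)=b_x-b_i.
\]
Thus $i$ is covered by $x$ or by a job between $i$ and $x$. Repeating this gives the chain. Adding up the covering inequalities gives the rest of (b).

For (c), let $w=w_x$ and take the chain of the first job in the queue. Its members before $x$ weigh less than $w$ in total. So the jobs ahead of $x$ weigh at most $(a+1)w$. If $x$ defers to $z$, then $w(x,z)\le aw/8$, and the weight ahead of $z$ is at most $(a+2)w+aw/8\le2aw$. A heavier job between $x$ and $z$ would have claim at least $\frac32aw$ and would cover $x$.

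Now consider the changes of state. By (a), Step 3 can only raise credits. It leaves them at most $aw/8+w(x,z)\le aw/4$, and it preserves the inequality in (a) because $\lambda$ is additive. A job that completes or is promoted has no heavier job ahead of it, by (c). It therefore does not contribute to $\lambda(X,Y)$ for any nonempty cells $X,Y$, and these values do not decrease. Rule~\eqref{eq:newcell} preserves (a), again by additivity. Finally, if a job is promoted from $X$ to $Y$, then $\kappa(Y)\ge\kappa(X)-\lambda(X,Y)$, either by (a) or by~\eqref{eq:newcell}.
\end{proof}

By (b), the favorite is the first job of its weight. A job can only become partial as the favorite. Hence the running job and every partial job are first in their cells.

The next lemma describes the state at the moment a frozen set is first disturbed.

\begin{lemma}[Freezing Lemma]\label{lem:freeze}
Let $S$ be a set of jobs that are active at time $s$. For any active job $i$, let
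\[
g_i=b_i-w(\{j\in S: j\text{ is ahead of }i\}).
\]
Suppose $g_j\le d$ for all $j\in S$ at time $s$. Let $\tau\ge s$ be the first time a job of $S$ runs, and let $x$ be the favorite at $\tau$. Then at time $\tau$ we have $g_x\le d$, and $g_i<d$ for each $i\notin S$ ahead of $x$.
\end{lemma}
\begin{proof}
The jobs of $S$ have not moved by time $\tau$, so they still satisfy $g_j\le d$ by Lemma~\ref{lem:basic}(d). If $x\notin S$, then $x$ defers to some $z\in S$. Let $j$ be the first job of $S$ with weight $w_x$. It is either $z$ or lies between $x$ and $z$, so Step 3 ensures $b_j-b_x=\lambda(x,j)$. By Lemma~\ref{lem:basic}(c), the jobs of $S$ between $x$ and $j$ are lighter than $x$. They thus weigh at most $\lambda(x,j)$, and $g_x\le g_j\le d$.

Now let $i\notin S$ be ahead of $x$. Let $j$ be the first job on its chain that lies in $S\cup\{x\}$. The jobs of $S$ between $i$ and $j$ are off the chain, so they weigh less than $b_j-b_i$. Hence $g_i<g_j\le d$.
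\end{proof}

\subsection{Proof of the Spacing Lemma}

Let $x$ be a partial job of weight $w$ at time $t$. Let $\tau_x$ be the time at which it first ran at its present level, and let $S$ be the set of jobs behind it at $\tau_x$. We first show that \emph{no job of $S$ runs during $[\tau_x,t]$}.

Job $x$ is the favorite at $\tau_x$, so Lemma~\ref{lem:freeze} applies with $d=b_x$. Step 3 never changes the credit of a cell that holds a partial job, so $b_x$ stays equal to $d$. Suppose that $z\in S$ is the first job of $S$ to run, at a time in $(\tau_x,t]$ when the favorite is $x'$. Then $g_x=b_x=d$, so $x$ is not ahead of $x'$. Also $x'\ne x$, since partial jobs do not defer. So $x'$ is ahead of $x$ and defers to $z$. We have $w_z\ge w$ by Lemma~\ref{lem:basic}(c), and $w_z\neq w$ because $z$ is the first partial job of its weight. Then $g_{x'}=b_{x'}\ge\frac32aw>d$, contradicting Lemma~\ref{lem:freeze}.

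It follows that $w(S)\le A<Mw/2$. The active weight at $\tau_x$ was therefore at most $2aw+w+w(S)<Mw$.

Let $z$ be the next partial job of weight $w$ behind $x$ at time $t$. Then $\tau_z<\tau_x$, because $z$ was the first job of its weight at $\tau_z$. Since $S$ is frozen, $z$ was the first partial job of weight $w$ at $\tau_x$, and $w(x,z)$ has not decreased since. As $x$ did not defer at $\tau_x$, at time $t$ we have
\begin{equation}\label{eq:gap}
w(x,z)>aw/8\qquad\text{or}\qquad\kappa(z)>aw/8.
\end{equation}

Suppose $\kappa(z)>aw/8$. We claim that throughout $[\tau_z,t]$, every nonempty cell $X$ of weight $w$ ahead of the cell of $z$ has $\kappa(X)\le\lambda(X,z)$. There is no such cell at $\tau_z$. The inequality is preserved by rule~\eqref{eq:newcell} and, by Lemma~\ref{lem:basic}(d), by the moves of other jobs. Step 3 can only be executed for weight $w$ with a partial job ahead of $z$, and then it too preserves the inequality. In particular, $\kappa(x)\le w(x,z)$.

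Now let $x_1,x_2,x_3$ be consecutive partial jobs of weight $w$, from front to back. Suppose both $w(x_1,x_2)$ and $w(x_2,x_3)$ are at most $aw/8$. By~\eqref{eq:gap}, both $\kappa(x_2)$ and $\kappa(x_3)$ exceed $aw/8$. But the previous paragraph gives $\kappa(x_2)\le w(x_2,x_3)\le aw/8$, a contradiction. So if there are $k$ partial jobs of weight $w$, then $\lfloor(k-1)/2\rfloor\cdot aw/8\le A$. This proves Lemma~\ref{lem:spacing}.\qed

\subsection{Cutting the Schedule at a Level}

For a job $j$ of level greater than $y$, define its \emph{$y$-debt} as $b_j$ minus the weight of the waiting jobs of level greater than $y$ that are ahead of $j$. The debt measures how much weight $j$ can hold back at levels $y$ and below. The time $s$ in the next lemma plays the role of the ``magical'' times of~\cite{GKLSY25}.

\begin{lemma}[Cut Lemma]\label{lem:cut}
Fix an integer $y$ and a power of two $\beta$. Call a job \emph{high} while its level exceeds $y$, and \emph{low} otherwise. Assume one of the following:
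\begin{enumerate}[(I),nosep]
\item $d=\frac54a\beta$; or
\item $d=a\beta$, a high job of weight $\beta$ runs at some time $\tau_0<t$, and the active weight is at least $M\beta$ throughout $[\tau_0,t]$.
\end{enumerate}
Then there is a time $s\le t$, with $s>\tau_0$ in case (II), such that the jobs released before $s$ and active at $s$ split into sets $S$ and $T$ with these properties:
\begin{enumerate}[(1),nosep]
\item During $[s,t)$, no high job of weight at most $\beta$ runs.
\item During $[s,t)$, the machine is busy and runs no job of $S$. At time $t$, every job of $S$ is high and has $y$-debt at most $d$.
\item $w(T)\le2a\beta$. Every job of $T$ has weight at most $\beta$, and at most $\beta/2$ in case (II).
\end{enumerate}
\end{lemma}
\begin{proof}
Call a time \emph{calm} if the machine is idle, or if a high job runs and all high jobs have debt at most $d$. Let $s$ be the supremum of the calm times before $t$; negative times count as idle.

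Consider a time at which a high job $z$ of weight $w$ runs, and let $x$ be the favorite. There are two situations.
\begin{enumerate}[(A)]
\item \emph{The favorite is high.} Let $j$ be behind $x$. The waiting jobs from $x$ up to but excluding $j$ weigh at least $w(x,j)$, because $w_x=w_z$. Since $w(x,j)\ge b_j-b_x$, the debt of $j$ is at most that of $x$. The jobs ahead of $x$ are lighter than $x$, so all debts are at most $aw$.
\item \emph{The favorite is low.} Then $x$ defers to $z$, and the debt of $z$ is at least $b_z-w(x,z)\ge\frac34aw$. The low jobs behind $x$ weigh at most $aw/8$. So each high job $j$ has debt at most $b_j-w(x,j)+aw/8+w\le b_x+aw/4\le\frac54aw$.
\end{enumerate}
In case (II) we only consider times in $[\tau_0,t]$, when Step 3 is never executed for a weight of at most $\beta$. Since $\frac34aw\le d$ implies $w\le\beta$, we get:
\begin{equation}\label{eq:B}
\text{in situation (B), if $\tfrac34aw\le d$, then $w\le\beta$, case (I) holds, and the time is calm.}
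\end{equation}

\emph{Property (1).} By (A) and~\eqref{eq:B}, every time at which a high job of weight at most $\beta$ runs is calm. This proves (1), and it shows that $s>\tau_0$ in case (II).

\medskip\emph{Property (2).} No time in $[s,t)$ is calm, so the machine is busy. If it is idle just before $s$, take $S=T=\emptyset$. Otherwise the state just before $s$ is calm and a high job runs in it. Let $T$ be the low jobs of this state, and let $S$ be its high jobs that are still active at $s$. If $s=t$, then $t$ is calm and (2) holds. So let $s<t$.

We check that $g_j\le d$ at time $s$ for each $j\in S$, in the notation of Lemma~\ref{lem:freeze}. The waiting high jobs that were ahead of $j$ belong to $S$ and are still ahead of $j$. If $j$ is promoted at $s$, the increase of its claim is at most the weight of the jobs it moves past, and these lie in $S$. So $g_j$ is at most the debt of $j$ just before $s$.

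Suppose that a job of $S$, of weight $w$, is the first to run, at time $\tau\in[s,t)$. In situation (A), each high job $i$ at or ahead of the favorite has debt at most $g_i$, and $g_i\le d$ by Lemma~\ref{lem:freeze}. By (A), all debts are then at most $d$. In situation (B), Lemma~\ref{lem:freeze} gives $\frac34aw\le b_x=g_x\le d$, so~\eqref{eq:B} applies. Either way $\tau$ is calm, a contradiction. Hence $S$ is frozen, and at time $t$ each $j\in S$ has debt at most $g_j\le d$.

\medskip\emph{Property (3).} Assume $T\ne\emptyset$ and consider the calm state just before $s$. In situation (B), the debt of $z$ shows that $\frac34aw\le d$. Then (3) follows from~\eqref{eq:B} and Lemma~\ref{lem:basic}(c).

In situation (A), take $i\in T$ and let $j$ be the first high job on its chain. The high jobs ahead of $j$ are waiting and are off the chain. Lemma~\ref{lem:basic}(b) therefore gives
\[
b_i+w(\text{low jobs behind $i$ that are off the chain})<\text{debt of }j\le d.
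\]
So $b_i<d$, and hence $w_i\le\beta$. The low jobs on the chain have distinct weights. Taking $i$ to be the first job in the queue gives $w(T)\le d+2\beta\le2a\beta$.

Finally, consider case (II). The job running at $\tau_0$ is the favorite, so all low cells of weight $\beta$ are empty at that time. Afterwards Step 3 is not executed for this weight. By~\eqref{eq:newcell}, every low cell of weight $\beta$ then has credit $0$. Its jobs have claim $a\beta=d$, so none of them lies in $T$.
\end{proof}

\subsection{Proof of the Volume Lemma}

Call a pair $(s,T)$ a \emph{$y$-window} if the following hold.
\begin{enumerate}[label=(W\arabic*),nosep,leftmargin=*]
\item During $[s,t)$ the machine is busy and runs only jobs that are in $T$ or are released at or after $s$.
\item During $[s,t)$ no job of $O\cup T$ runs at a level greater than $y$.
\item At time $t$, every active job outside $T$ that was released before $s$ has level greater than $y$ and $y$-debt at most $\frac54aB$.
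\end{enumerate}
Case (I) of the Cut Lemma with $\beta=B$ gives a $y$-window for every $y$. We call it the \emph{standard} window and write $S_y$ for its frozen set.

Let $m_i$ be the highest level at which job $i$ runs before $t$, with $m_i=-\infty$ if it does not run. In a $y$-window, the optimum finishes by time $t$ all jobs outside $O$ that are released in $[s,t]$. Their total size is thus at most $t-s$. The algorithm spends all of $[s,t)$ on these jobs and on $O\cup T$. By (W2) and~\eqref{eq:level},
\begin{equation}\label{eq:window}
\sum_{j\text{ active},\ j\notin O,\ q_j\ge s}r_j\ \le\sum_{i\in O\cup T,\ m_i\le y}w_i2^{m_i+1}.
\end{equation}

\paragraph{Part (ii).} Take the standard $y$-window. If $s=t$, then all jobs of level at most $y$ lie in $T$, although $w(T)\le2aB$. So $s<t$. Job $z$ runs just before $t$ at a level greater than $y$. By (W2) and (W1), $z\notin O\cup T$ and $q_z\ge s$. Now~\eqref{eq:window} gives $r_z\le(B+2aB)2^{y+1}\le3aB\cdot2^{y+1}$.

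\paragraph{Part (i): Choosing the Windows.} If $w_j>4\max\{A/a,B\}$, then every level below $\ell_j$ is admissible for $j$. For such jobs, we lower $\hat y_j$ until $r_j2^{-\hat y_j}>52aB$. Any set $E$ that satisfies the displayed inequality of the lemma must then contain them.

Let $y^-=\min_j\hat y_j$. Let $y^+$ be the least $y\ge y^-$ with $w(S_y)<MB$. It exists because $S_y=\emptyset$ for large $y$. We choose a $y$-window $(s_y,T_y)$ for each $y\in[y^-,y^+]$, from the top down. All jobs in the sets $T_y$ will have weight at most $B$.

For $y^+$ and $y^+-1$ we take the standard windows. If $y^+-1\ge y^-$, then $w(S_{y^+-1})\ge MB$. In that case the active weight is at least $MB$ throughout $[s_{y^+-1},t]$. For $y\le y^+-2$ we proceed as follows.
\begin{itemize}
\item If no job of $O\cup T_{y+1}$ runs at level $y+1$ during $[s_{y+1},t)$, we keep the previous window. It is a $y$-window, since a $y$-debt is at most the corresponding $(y+1)$-debt.
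\item Otherwise, call a heaviest such job the \emph{trigger}. Let $\beta\le B$ be its weight, and let $\tau_0\in[s_{y+1},t)$ be a time at which it runs at level $y+1$. Case (II) of the Cut Lemma gives $(s_y,T_y)$ with $s_y>\tau_0$. Properties (W1) and (W3) follow from property (2) of that lemma. For jobs of weight at most $\beta$, (W2) follows from property (1). For heavier jobs of $O$, it follows from the choice of the trigger and from (W2) for the previous window.
\end{itemize}

\paragraph{Part (i): Summing over the Windows.} Let $\beta_1,\beta_2,\dots$ be the weights of the triggers in order. A job is a trigger at most once, because it is already at level at least $y+1$ when the new window starts. Every trigger after the first lies either in $O$ or in the set $T$ created by the previous trigger. In the latter case $\beta_k\le\beta_{k-1}/2$. Therefore
\[
\sum_k\beta_k\le2\big(\beta_1+w(O)\big)\le4B.
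\]
Let $Z=O\cup\bigcup_yT_y$. Then $w(Z)\le B+2\cdot2aB+2a\cdot4B\le13aB$. Put $E=Z\cup S_{y^+}$, so that $w(E)\le13aB+MB\le3MB$.

Let $j\notin E$ be active, and let $y=\min\{\hat y_j,y^+\}$. We claim that $q_j\ge s_y$. If $y=y^+$, this holds because $j\notin S_{y^+}\cup T_{y^+}$. Otherwise $y$ is admissible for $j$. Then either $\ell_j=y$, or the $y$-debt of $j$ is at least $\frac34aw_j-\frac14aw_j\ge2aB$. In both cases (W3) gives the claim. By~\eqref{eq:window},
\[
\sum_{j\text{ active},\ j\notin E}r_j2^{-\hat y_j}\le\sum_{y=y^-}^{y^+}2^{-y}\sum_{i\in Z,\ m_i\le y}w_i2^{m_i+1}\le4w(Z)\le52aB.
\]
This proves Lemma~\ref{lem:volume}.\qed

\section{The Scan Lemma}\label{sec:scan}

All jobs in this section have weight $w$ and are released by time $t$.

\paragraph{Part (i).} These jobs start at the same level, and only the first job of a cell ever runs. By induction, they enter each cell in order of release. So an older active job never has a lower level than a newer one. Moreover, a job runs only at levels strictly below those of all older active jobs.

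Let $i$ be a completed job that is newer than $j_k$. It last ran at a level below $y_k$, so $p_i\le\theta_{i,y_k}$ and $i$ does not survive $y_k$. Every job numbered between $j_k$ and $j_{k-1}$ is completed, since otherwise its level would lie in $\mathcal Y$. Also, $j_k$ survives $y_k$. Hence $j_k$ is the newest survivor of $y_k$ that is older than $j_{k-1}$. In the same way, all survivors of $y_1$ that are newer than $j_1$ are active. So $j_1$ is the $m$-th newest survivor of $y_1$ for some $m\le A/w$.

\paragraph{Part (ii).} Patterns do not refer to the schedule, so we may reveal the variables $\xi_i$ in any order. Write $\rho_{i,y}=\xi_i-u$, where $u=K(1-p_i/(w2^y))$ is deterministic. The density $f$ of $\xi_i$ is decreasing on $(0,\ln n)$, and on this interval
\[
f(v)=\frac{e^{-v}}{1-1/n}=\Pr[\xi_i>v]+\frac1{n-1}.
\]
Therefore, on $(0,\infty)$, the density of $\rho_{i,y}$ is at most $\Pr[i\text{ survives }y]+1/(n-1)$.

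Fix a pattern and reveal the $\xi_i$ from the newest job to the oldest. Condition on everything revealed up to the selection of $j_{k-1}$. The variables of the older jobs are still independent and have their original distribution. Let $\pi_i$ be the conditional probability that the search for $j_k$ reaches job $i$. On the event that $j_k$ exists, the slack $\rho_{j_k,y_k}$ has density at most
\[
\sum_i\pi_i\Big(\Pr[i\text{ survives }y_k]+\frac1{n-1}\Big)\le1+\frac n{n-1}\le3.
\]
So for any $c>0$, the conditional expectation of $\mathbf 1(j_k\text{ exists})\cdot e^{-c\rho_{j_k,y_k}}$ is at most $3/c$. Define
\[
U=\mathbf 1(\text{feasible})\cdot m^{-2}\,(4L)^{-|F|}\,(\Lambda/24)^{N-|F|}\,e^{-\Lambda R}.
\]
Applying the bound with $c=\Lambda2^{y_k-y_{k-1}}$ for each $k\notin F$ gives
\[
\EX[U]\le m^{-2}\prod_{k\in F}\frac1{4L}\ \prod_{k\notin F}\frac{2^{-(y_k-y_{k-1})}}{8}.
\]
We sum this over all patterns, one position $k$ at a time. The choices with $k\in F$ contribute at most $L/(4L)=1/4$. Those with $k\notin F$ contribute at most $\sum_{g\ge0}2^{-g}/8=1/4$. The total is at most $\sum_{m\ge1}m^{-2}\sum_{N\ge1}2^{-N}\le2$. By Markov's inequality, with probability at least $1-2/Q$ every pattern has $U\le Q$. Taking logarithms and using $\ln(4L)\le h$ proves Lemma~\ref{lem:scan}.\qed

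\section{Scheduling with Predictions}\label{sec:pred}

\begin{proof}[Proof of Theorem~\ref{thm:pred}]
Give job $j$ the fixed level $\lfloor\log_2(\hat p_j/w_j)\rfloor$. The jobs of one weight use at most $L=\lceil\log_2\hat P\rceil+1$ levels. Run \GLF{} with $M=2^{14}L$ and $a=96\log_2M$, so that $M\ge8a$.

Adding a constant to all levels does not change the schedule. For the analysis we add $\lceil\log_2\mu_2\rceil$. Then~\eqref{eq:level} holds, and a fresh job has $r_j=p_j\ge w_j2^{\ell_j}/(2\mu)$.

Fix $t$ with $A\ge aB$, and apply Lemma~\ref{lem:volume}(i) with $\hat y_j=\ell_j$. The fresh jobs outside $E$ weigh at most $104\mu aB$. Next consider the partial jobs outside $E$. Those with $w\le2A/M$ weigh at most $4LA/M\le A/4$. By Lemma~\ref{lem:spacing}, each of the at most $\log_2M$ weights in $(2A/M,4A/a]$ contributes at most $2w+16A/a\le24A/a$, for a total of at most $A/4$. All heavier jobs lie in $E$. Hence
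\[
A\le104\mu aB+A/2+3MB.
\]
So $A(t)=O(\mu a+M)\cdot B(t)$ at all non-event times, and we integrate over $t$.
\end{proof}

\section{Closing Remarks}

We have shown that the randomized competitive ratio of non-clairvoyant weighted flow time on one machine lies between $\Omega(\log n)$ and $O(\log n\,(\log\log n)^2)$. Two questions remain. Is the true ratio $\Theta(\log n)$, or do weights have a small but unbounded price? And can the same guarantee be reached without a bound on $n$, as is possible for unit weights? The main obstacle there is that increasing $a$ during the execution raises the claims of frozen jobs.

\end{document}
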